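\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ann}{\operatorname{Ann}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:solvable}}
\newtheorem*{thmB}{Theorem~\ref{thm:kazhdan}}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bfseries Definition}
\newtheorem{example}[theorem]{\bfseries Example}
\newtheorem{remark}[theorem]{\bfseries Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Strong scale-invariance]{Strong scale-invariance for solvable groups and for Kazhdan groups}
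\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated group is strongly scale-invariant if it has an injective endomorphism whose iterated images have finite index and finite intersection. Nekrashevych and Pete asked whether such a group is virtually nilpotent. We settle this question for all torsion-free solvable groups and all metabelian groups, where the answer is yes. Previous results on solvable groups required finite abelian ranks. Our main tool is a representation over $\Q$ which exists for every strongly scale-invariant group. In the opposite direction, we use $*$-commuting covering maps of the multiplicative group to construct strongly scale-invariant groups with Kazhdan's property~(T). Every finitely generated linear group in positive characteristic embeds into one of them.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Multiplication by $2$ identifies $\Z^d$ with a subgroup of finite index, and only $0$ lies in all of its iterated images. Expanding endomorphisms of nilpotent groups behave in the same way, and Gromov's work on expanding maps \cite{Gro} suggests that nilpotence is responsible for this. To make the question precise, let $G$ be a finitely generated group and $\theta$ an injective endomorphism with $[G:\theta(G)]<\infty$, and set
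\[G_\theta:=\bigcap_{n\in\N}\theta^n(G).\]
The group $G$ is \emph{strongly scale-invariant} if $G_\theta$ is finite for some such $\theta$. For infinite $G$, the triple $(G,\N,\theta)$ is an irreversible algebraic dynamical system of finite type in the sense of Nicolai Stammeier \cite{Sta1}, and $G_\theta=\{1\}$ is his notion of minimality. If $G$ is abelian, minimality is equivalent to simplicity of the associated C*-algebra, see \cite{Sta2}.

Itai Benjamini conjectured that a finitely generated group is virtually nilpotent whenever it has a descending chain of finite index subgroups, all isomorphic to the group, with finite intersection. Volodymyr Nekrashevych and G\'abor Pete refuted this with the lamplighter groups, among others. Their chains do not come from a single endomorphism, and they asked whether strongly scale-invariant groups are virtually nilpotent, see \cite[Question~1.1]{NP}.

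Wouter van Limbeek analysed the case where all $\theta^n(G)$ are normal \cite{vL}. Together with Steven Hurder and Olga Lukina, he obtained a positive answer when the intersection stays finite in an associated profinite group \cite{HLL}. Jonas Der\'e gave a positive answer for virtually polycyclic groups \cite{Der}, see also \cite{War}. The strongest published or announced result on solvable groups that we can refer to is due to Der\'e and Mark Pengitore and covers virtually solvable groups of finite abelian ranks, see \cite[Theorem~7.9]{DP}. Their argument uses a rational algebraic hull. It thus leaves out wreath products such as $\Z\wr\Z$ and the lamplighter groups, as well as free solvable groups. Our first result needs no assumption on ranks:

\begin{thmA}
A strongly scale-invariant group $G$ is virtually nilpotent in each of the following cases:
\begin{enumerate}
\item[$(1)$] $G$ is virtually solvable and has no infinite normal subgroup of finite exponent. This includes all torsion-free solvable groups.
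\item[$(2)$] $G$ is virtually metabelian.
\item[$(3)$] $G$ has no non-abelian free subgroup, and its profinite completion has no infinite closed normal subgroup of finite exponent.
\end{enumerate}
\end{thmA}

\noindent The point is that linearity over $\Q$ can be extracted from the endomorphism. As in \cite{HLL}, we start from Colin Reid's decomposition of a profinite group with an endomorphism \cite{Rei}. The structure theory of Helge Gl\"ockner and George Willis \cite{GW} then provides $p$-adic representations. We show that their faithfulness on the contracted part survives small perturbations, so that their coefficients can be moved into a number field, see Theorem~\ref{thm:rational}. The final step counts twisted conjugacy classes, a classical device from the theory of Reidemeister numbers, which also appear in \cite{Der}.

The second half of the paper shows how differently matters stand outside these classes:

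\begin{thmB}
Let $p$ be a prime. Every finitely generated linear group over a field of characteristic $p$ embeds into an infinite group $G$ with property~(T) that has an injective endomorphism $\theta$ with $[G:\theta(G)]<\infty$ and $G_\theta=\{1\}$. There is such a pair $(G,\theta)$ with $[G:\theta(G)]=p^3$.
\end{thmB}

\noindent Following \cite{NP}, we let $G$ act by affine maps on power series and take $\theta$ to be conjugation by a contraction. Then $G_\theta$ stabilizes the fixed point of the contraction. Topological freeness only shows that generic points have trivial stabilizer, whereas we have to deal with one prescribed point. Here we use the idea at the heart of \cite{Sta2}. Independent endomorphisms with finite kernels $*$-commute: each permutes the kernel of the other and commutes with the transfer operator of the other. We apply this to coprime power maps. One of them enters the contraction, the others enter the group, and $*$-commutativity forces the translates of the fixed point to be linearly independent, see Proposition~\ref{prop:independence}. Property~(T) then comes from theorems of Mikhail Ershov, Andrei Jaikin-Zapirain and Martin Kassabov \cite{EJ,Kas}.

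The same construction shows that the hypotheses in (1) and (2) are needed, see Example~\ref{ex:solvable}. We do not decide the question for finitely presented groups or for arbitrary torsion-free groups.

\section{The contraction group and a rational representation}

\noindent The aim of this section is Theorem~\ref{thm:rational}, which does not assume solvability. Throughout Sections~1 and~2, $G$ is a finitely generated group and $\theta$ is an injective endomorphism such that $[G:\theta(G)]$ and $G_\theta$ are finite. We write $\iota:G\to\widehat G$ for the profinite completion and $I_m$ for the intersection of all subgroups of $G$ of index at most $m$. Then $I_m$ is normal of finite index, and $\theta(I_m)\subset I_m$.

\begin{remark}\label{rem:reductions}
The standing assumptions are preserved if we replace $\theta$ by a power, or $G$ by $I_m$, or $G$ by $G/F$ for a finite normal subgroup $F$ with $\theta(F)\subset F$. In the last case $\theta(F)=F$, so $\theta^n(G)F=\theta^n(G)$ for all $n$. Fixed points of a power of $\theta$ belong to $G_\theta$ and are thus finite in number. Finally, if a subgroup $X$ satisfies $\theta^{-1}(X)=X$, then $\theta(X)=X\cap\theta(G)$ has finite index in $X$.
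\end{remark}

\noindent The following decomposition is due to Reid \cite{Rei}. We recall the short argument.

\begin{lemma}\label{lem:reid}
The map $\theta$ extends to an injective, continuous, open endomorphism of $\widehat G$. There are closed subgroups $N$ and $D$ with $\widehat G=N\rtimes D$ such that
\begin{enumerate}[(i)]
\item $\theta(N)$ is open in $N$, $\bigcap_n\theta^n(N)=\{1\}$ and $\theta(D)=D$,
\item $\theta^n(y)\to1$ and $\theta^{n!}(d)\to d$ for all $y\in N$ and $d\in D$, and
\item $\iota^{-1}(D)=G_\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\theta^n(G)$ has finite index, its closure in $\widehat G$ is open, is its profinite completion, and has preimage $\theta^n(G)$ in $G$. This gives the first claim. For large $n$, the finite group $G/I_m$ is the semidirect product of the kernel $N_m$ and the image $D_m$ of the map induced by $\theta^n$. These do not depend on $n$, and $\theta$ permutes $D_m$. The inverse limits $N$ and $D$ of these groups satisfy (i) and (ii). Since $D=\bigcap_n\theta^n(\widehat G)$, we also get (iii).
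\end{proof}

\noindent Let $\widetilde N=\bigcup_n\theta^{-n}(N)$ be the direct limit of $N$ along $\theta$. It is a totally disconnected, locally compact group containing $N$ as an open subgroup, and $\theta$ is a contractive automorphism of it. By \cite[Theorems~A and~B]{GW} and \cite[Theorem~3.5]{Wan}, every such group splits as
\[\widetilde N=T\times U,\qquad U=\prod_{p\in\pi}U_p,\]
where $T$ has finite exponent $e$, $\pi$ is a finite set of primes, and $U_p$ is the group of $\Q_p$-points of a unipotent algebraic group. All factors are preserved by topological automorphisms. Indeed, $T$ consists of the torsion elements, $U$ of the $e$-th powers, and $U_p$ of the $y\in U$ with $y^{p^n}\to1$.

\begin{lemma}\label{lem:perturb}
For each $p\in\pi$, there are a continuous representation $\rho_p:\widehat G\to\GL_m(\Z_p)$, a number field $E\subset\Q_p$ and $S_p\in\GL_m(E)$ such that
\begin{enumerate}[(i)]
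\item $\rho_p(\iota(G))\subset\GL_m(E)$,
\item $\rho_p(\theta(g))=S_p\rho_p(g)S_p^{-1}$ for all $g\in\widehat G$, and
\item $\rho_p$ is injective on $N\cap U_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The action of $D$ on $N$ extends continuously to $\widetilde N$ by
\[d\cdot\theta^{-n}(y):=\theta^{-n}\big(\theta^n(d)\,y\,\theta^n(d)^{-1}\big).\]
Projecting $N$ to $U_p$, we obtain a continuous homomorphism from $\widehat G$ to $U_p\rtimes\Aut(U_p)$. It turns $\theta$ into conjugation by $\theta|_{U_p}$. Continuous automorphisms of $U_p$ correspond to automorphisms of its Lie algebra, so the target is the group of $\Q_p$-points of a linear algebraic group. Hence there are $\rho:\widehat G\to\GL_m(\Q_p)$ and $S\in\GL_m(\Q_p)$ satisfying (ii) and (iii). By compactness, we may assume $\rho(\widehat G)\subset\GL_m(\Z_p)$.

The set $C:=(N\cap U_p)\setminus\theta(N\cap U_p)$ is compact and does not contain $1$. So there is $j\geq1$ with
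\begin{equation}\label{eq:separate}
\rho(y)\not\equiv1 \pmod{p^j}\quad\text{for all }y\in C.
\end{equation}
Let $g_1,\dots,g_l$ generate $\iota(G)$, and let $\mathcal A\subset\Q_p$ be the $\Q$-algebra generated by the entries of $S^{\pm1}$ and the $\rho(g_i)^{\pm1}$. Write its field of fractions as $\Q(\xi)(\eta)$, where $\xi$ is a finite, algebraically independent tuple and $\eta$ is algebraic over $\Q(\xi)$. For a suitable $0\neq h\in\Q[\xi]$, the minimal polynomial of $\eta$ has coefficients in $\Q[\xi,h^{-1}]$ and $\mathcal A\subset\Q[\xi,h^{-1},\eta]$. As $\eta$ is a simple root, Hensel's lemma allows us to move $\xi$ to a nearby rational tuple and $\eta$ to a nearby root in $\Q_p$ of the specialized polynomial. This yields a homomorphism $\kappa$ from $\mathcal A$ onto a number field $E\subset\Q_p$ such that $\kappa(\rho(g_i))\equiv\rho(g_i) \pmod{p^j}$ for all $i$.

Thus $\kappa\circ\rho\circ\iota$ maps $G$ into the profinite group $\GL_m(\Z_p)$. Let $\rho_p$ be its continuous extension to $\widehat G$ and $S_p:=\kappa(S)$. Then (i) is clear. Both (ii) and the congruence $\rho_p\equiv\rho\pmod{p^j}$ hold on $\iota(G)$, hence on $\widehat G$. Every $y\neq1$ in $N\cap U_p$ has the form $\theta^n(y_0)$ with $y_0\in C$. By (ii), $\rho_p(y)$ is conjugate to $\rho_p(y_0)$, which is non-trivial by \eqref{eq:separate}.
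\end{proof}

\begin{theorem}\label{thm:rational}
There are a representation $\rho:G\to\GL_m(\Q)$ and $S\in\GL_m(\Q)$ with $\rho(\theta(g))=S\rho(g)S^{-1}$ for all $g\in G$ such that the following hold:
\begin{enumerate}[(a)]
\item If $A\subset\ker\rho$ is normal in $G$ and $\iota(A)$ is abelian, then $A$ has finite exponent.
\item If $\widehat G$ has no infinite closed normal subgroup of finite exponent, then $\ker\rho$ is finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Restrict scalars to $\Q$ in the representations $\rho_p\circ\iota$ and the matrices $S_p$, and let $\rho$ and $S$ be the direct sums over $p\in\pi$. If $\pi$ is empty, take the trivial representation. Then $\ker\rho=\iota^{-1}(W)$ for the closed, normal, $\theta$-invariant subgroup $W:=\bigcap_{p\in\pi}\ker\rho_p$ of $\widehat G$.

Compact subgroups of $U_p$ are pro-$p$ groups. Hence a compact subgroup of $U$ is the product of its intersections with the $U_p$, and Lemma~\ref{lem:perturb}~(iii) gives $W\cap N\cap U=\{1\}$. Therefore
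\begin{equation}\label{eq:exponent}
y^e=1\quad\text{for all }y\in W\cap N.
\end{equation}
If $yd\in W$ with $y\in N$ and $d\in D$, then $d=\lim_n\theta^{n!}(yd)\in W$. So we also have
\begin{equation}\label{eq:split}
W=(W\cap N)(W\cap D).
\end{equation}

For (a), the closure $\overline A$ of $\iota(A)$ is an abelian normal subgroup of $\widehat G$ inside $W$. Let $b\in\iota(A)$. For $y\in N$, we have $[b,y]\in\overline A\cap N$ and hence $[b^e,y]=[b,y]^e=1$. Thus $b^e$ centralizes $N$. Write $b^e=yd$ according to \eqref{eq:split}. Then $y$ commutes with $d$, so $b^{e^2}=d^e\in D$ by \eqref{eq:exponent}. By Lemma~\ref{lem:reid}~(iii), all $e^2$-th powers in $A$ lie in the finite group $G_\theta$.

In the situation of (b), $W\cap N$ is finite by \eqref{eq:exponent}. As $\theta$ permutes it and contracts it to $1$, it is trivial. So $W\subset D$ and $\ker\rho\subset G_\theta$.
\end{proof}

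\section{Solvable groups}

\noindent We now show that the representation from Theorem~\ref{thm:rational} forces nilpotence in the cases listed in the introduction. The argument rests on the fact that finiteness of the set of fixed points passes to suitable quotients.

\begin{lemma}\label{lem:fixed}
Let $\varphi$ be an endomorphism of a group $\Gamma$ with finitely many fixed points, and let $B$ be an abelian normal subgroup with $\varphi(B)\subset B$. If $(\varphi-1)B$ has finite index in $B$, then $\varphi$ has finitely many fixed points in $\Gamma/B$. The index is finite whenever $B$ is torsion-free of finite rank.
\end{lemma}
\begin{proof}
If $Bg$ is fixed, then $\delta(g):=\varphi(g)g^{-1}\in B$, and $\delta(bg)=\delta(g)\varphi(b)b^{-1}$ for $b\in B$. So every fixed coset has a representative $g$ with $\delta(g)$ in a given finite transversal of $(\varphi-1)B$. If $\delta(g)=\delta(h)$, then $\varphi$ fixes $h^{-1}g$. Hence there are only finitely many such representatives.

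If $B$ is torsion-free of finite rank, then $\varphi-1$ is injective on $B$. It is thus a root of an integer polynomial with constant term $c\neq0$. So $(\varphi-1)B$ contains $cB$, which has finite index.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\rho$ be as in Theorem~\ref{thm:rational}, and suppose $\Gamma:=\rho(G)$ is virtually solvable. Then abelian subgroups of $\Gamma$ have finite torsion-free rank. If $\ker\rho$ is finite, then $G$ is virtually nilpotent.
\end{lemma}
\begin{proof}
Let $\mathbf G$ be the identity component of the Zariski closure of $\Gamma$. It is solvable, and normalized by $S$ because $S\Gamma S^{-1}\subset\Gamma$. Let $\mathbf U=\mathbf U_0\supset\mathbf U_1\supset\dots$ be the derived series of its unipotent radical, and put $\Gamma^\circ:=\Gamma\cap\mathbf G$ and $\Gamma_i:=\Gamma\cap\mathbf U_i$. Then $\Gamma^\circ/\Gamma_0$ is finitely generated abelian, and each $\Gamma_i/\Gamma_{i+1}$ embeds into a finite-dimensional rational vector space. This proves the first claim.

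By the Lie--Kolchin theorem, $\mathbf G$ is triangularizable. Its diagonal characters have common kernel $\mathbf U$ and are permuted by $S$. So conjugation $\varphi$ by some positive power of $S$ is trivial on $\Gamma^\circ/\Gamma_0$. If $\ker\rho$ is finite, then $\varphi$ has finitely many fixed points in $\Gamma^\circ$ by Remark~\ref{rem:reductions}. Applying Lemma~\ref{lem:fixed} successively to the groups $\Gamma_i/\Gamma_{i+1}$, starting at the bottom, we find that the same is true in $\Gamma^\circ/\Gamma_0$. Hence the nilpotent group $\Gamma_0$ has finite index in $\Gamma$. The centralizer of $\ker\rho$ in $\rho^{-1}(\Gamma_0)$ is then nilpotent and of finite index in $G$.
\end{proof}

\noindent For metabelian groups, we also have to control torsion modules, about which $\rho$ says nothing. We use the following special case of Grothendieck's finiteness theorem in local cohomology. For an element $v$ of a module over a commutative ring $R$, let $\dim v$ denote the Krull dimension of $R/\Ann(v)$.

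\begin{lemma}\label{lem:finiteness}
Let $R$ be a finitely generated commutative ring and $C\subset\widetilde C$ be $R$-modules. Suppose that $C$ is finitely generated, that cyclic submodules of $\widetilde C/C$ are finite, and that $\dim v\geq2$ for all $0\neq v\in\widetilde C$. Then $\widetilde C$ is finitely generated.
\end{lemma}
\begin{proof}
Every non-zero submodule of $\widetilde C$ meets $C$ non-trivially. Assume $\widetilde C\neq0$, let the prime $\mathfrak p$ be maximal among the annihilators of non-zero elements, and set $X:=\{v\in\widetilde C\mid\mathfrak pv=0\}$. Multiplication by generators of $\mathfrak p$ embeds $\widetilde C/X$ into a finite power of $\widetilde C$. So the hypotheses hold for $C/(C\cap X)\subset\widetilde C/X$. By Noetherian induction on $C$, it suffices to show that $X$ is finitely generated.

The $R/\mathfrak p$-module $X$ is torsion-free and has the same finite rank $r$ as $C\cap X$. The normalization $\mathcal O$ of $R/\mathfrak p$ is a finitely generated $R$-module. Embed $X$ into $\operatorname{Frac}(\mathcal O)^r$ so that $C\cap X\subset\mathcal O^r$. Each $v\in X$ is multiplied into $\mathcal O^r$ by an ideal of finite index in $\mathcal O$. As $\dim\mathcal O\geq2$, this ideal lies in no prime of height one. Normality gives $v\in\mathcal O^r$, so $X\subset\mathcal O^r$.
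\end{proof}

\begin{theorem}\label{thm:solvable}
A strongly scale-invariant group $G$ is virtually nilpotent in each of the following cases:
\begin{enumerate}
\item[$(1)$] $G$ is virtually solvable and has no infinite normal subgroup of finite exponent.
\item[$(2)$] $G$ is virtually metabelian.
\item[$(3)$] $G$ has no non-abelian free subgroup, and $\widehat G$ has no infinite closed normal subgroup of finite exponent.
\end{enumerate}
\end{theorem}
\begin{proof}
Case (3) follows from Theorem~\ref{thm:rational}~(b), the Tits alternative and Lemma~\ref{lem:linear}.

For (1), it suffices to show that $\ker\rho$ is finite. If it is not, it contains an infinite solvable normal subgroup of $G$. Let $A_0$ be the last infinite term of its derived series. As $[A_0,A_0]$ is finite, we have $[A_0,A_0]\cap I_m\subset\ker\iota$ for large $m$. Then $A_0\cap I_m$ is an infinite normal subgroup with abelian image in $\widehat G$. By Theorem~\ref{thm:rational}~(a) it has finite exponent, a contradiction.

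For (2), we may assume that $G$ is metabelian, see Remark~\ref{rem:reductions}. The ascending union $A:=\bigcup_n\theta^{-n}([G,G])$ is abelian and normal, and $\theta^{-1}(A)=A$. So $\theta$ induces an injective endomorphism $\alpha$ of the abelian group $Q:=G/A$, with image of finite index. Extend $\alpha$ to $R:=\Z[Q]$. Then $A$ is a finitely generated $R$-module and $\theta(rv)=\alpha(r)\theta(v)$ for $r\in R$ and $v\in A$. As $R$ is finite over $\alpha(R)$, we have $\dim\theta(v)=\dim v$.

Let $B$ be the torsion subgroup of $A$. It is a finitely generated $R$-module, hence of finite exponent. Its largest finite submodule consists of the elements of dimension at most $0$ and is thus $\theta$-invariant. After factoring it out, we may assume that $B$ has no non-zero finite submodule. If $B=0$, then (1) applies. So we assume $B\neq0$ and derive a contradiction in three steps. We will use that
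\begin{equation}\label{eq:ann}
\alpha(\Ann X)\subset\Ann X\quad\text{for submodules $X\subset B$ with }\theta^{-1}(X)=X.
\end{equation}
Indeed, for $r\in\Ann X$, the element $\alpha(r)$ kills the finite index subgroup $\theta(X)$ of $X$, so $\alpha(r)X$ is a finite submodule.

\smallskip\noindent\emph{Step 1: $B$ has dimension one.} Let $B_1:=\{v\in B\mid\dim v\leq1\}$ and $J:=\Ann B_1$. By the Artin--Rees lemma, $J^lB\cap B_1=0$ for some $l$, and \eqref{eq:ann} gives $\theta(J^lB)\subset J^lB$. The direct limit $\widetilde B=\bigcup_n\theta^{-n}(B)$ of $B$ along $\theta$ is an $R$-module via $r\theta^{-n}(v)=\theta^{-n}(\alpha^n(r)v)$. Each $\theta^{-n}(B)$ is a submodule containing $B$ with finite index. The submodule $\widetilde C:=\bigcup_n\theta^{-n}(J^lB)$ of $\widetilde B$ satisfies $\theta(\widetilde C)=\widetilde C$, and its non-zero elements have dimension at least two. By Lemma~\ref{lem:finiteness} with $C=\widetilde C\cap B$, it is finitely generated, so it lies in some $\theta^{-n}(B)$. Applying powers of $\theta$, we get $\widetilde C\subset G_\theta$. Thus $\widetilde C$ is finite and $J^lB=0$. As $\dim R/J\leq1$, this shows $B=B_1$.

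\smallskip\noindent\emph{Step 2: A power of $\theta$ is $R$-linear on $B$.} The associated primes $\mathfrak p_1,\dots,\mathfrak p_r$ of $B$ all have dimension one, and the fields $F_i:=\operatorname{Frac}(R/\mathfrak p_i)$ are global function fields. Write $B^\alpha$ for $B$ with $R$ acting through $\alpha$. Its associated primes are the one-dimensional primes $\alpha^{-1}(\mathfrak p_i)$. The map $\theta:B\to B^\alpha$ is linear and injective with finite cokernel, so $\mathfrak p\mapsto\alpha^{-1}(\mathfrak p)$ permutes the $\mathfrak p_i$. Passing to a power of $\theta$, we may assume that it fixes them. Then $\alpha$ acts on $F_i$, and
\[\operatorname{length}B_{\mathfrak p_i}=\operatorname{length}(B^\alpha)_{\mathfrak p_i}=[F_i:\alpha(F_i)]\cdot\operatorname{length}B_{\mathfrak p_i}.\]
So $\alpha$ is an automorphism of $F_i$. A global function field has only finitely many automorphisms, so we may assume that $\alpha$ is trivial on every $F_i$.

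Let $\overline Q$ be the image of $Q$ in $\Aut(B)$. By \eqref{eq:ann}, $\alpha$ induces an endomorphism of $\overline Q$, which is injective because $\theta$ is. The kernel of $\overline Q\to\prod_iF_i^\times$ acts unipotently on a group of finite exponent. It is therefore a finitely generated abelian torsion group, hence finite. As $\alpha$ is trivial modulo this kernel, each generator of $\overline Q$ is periodic. So a power of $\alpha$ is trivial on $\overline Q$, and we replace $\theta$ by that power.

\smallskip\noindent\emph{Step 3: The contradiction.} The kernel of $\theta-1$ on $B$ is a finite submodule, hence zero. So $\theta-1$ is bijective on the modules $B_{\mathfrak p_i}$, which have finite length, and its cokernel on $B$ is finite. By Theorem~\ref{thm:rational}~(a), we have $A\cap\ker\rho\subset B$. Thus the torsion-free group $A/B$ has finite rank by Lemma~\ref{lem:linear}. Two applications of Lemma~\ref{lem:fixed} show that $\alpha$ has finitely many fixed points in $Q$. Hence $Q/(\alpha-1)Q$ is finite, and so is its quotient $\overline Q$. But then $B$ is finite, which is absurd.
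\end{proof}

\section{$*$-commuting covering maps and a free orbit}

\noindent This section produces power series whose translates under a group of substitutions are linearly independent, see Proposition~\ref{prop:independence}. They will be the coordinates of the fixed point in Section~4.

Let $k:=\F_p$, $V:=k((t))$ and $z:=1+t$. Fix $d\geq1$ and distinct primes $a,b_1,\dots,b_d$ different from $p$, and let $c$ be their product. Inside $\Q^\times$, consider
\[\Sigma:=\langle a,b_1,\dots,b_d\rangle,\qquad\Sigma_0:=\langle c,b_2,\dots,b_d\rangle,\]
so that $\Sigma=\langle a\rangle\times\Sigma_0$. Let $P$ be the monoid generated by $b_1,\dots,b_d$. The group $1+tk[[t]]$ is uniquely $c$-divisible, so $z^r$ is defined for $r\in\Z[1/c]$. For $r\in\Sigma$, the series $t_r:=z^r-1$ has valuation one. Hence $\sigma_r(z):=z^r$ defines an action $\sigma$ of $\Sigma$ on $V$ by field automorphisms that preserve the valuation. The subfield
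\[K:=\bigcup_{j\in\N}k(z^{1/c^j})\]
is invariant. We set $\psi(f):=t\sigma_a(f)$ for $f\in V$. This is an additive bijection of $V$ that raises valuations by one. So for $\beta\in k[z]$, the equation
\begin{equation}\label{eq:mahler}
x=\beta+t\sigma_a(x)
\end{equation}
has a unique solution in $V$, namely $\sum_{j\geq0}\psi^j(\beta)\in k[[t]]$.

\begin{remark}\label{rem:star}
For $u\in P$, the $a$-th and the $u$-th power map are $*$-commuting covering maps of $\bar k^\times$. The two consequences of this that we need are the algebraic counterparts of those in \cite[Section~1]{Sta2}.
\begin{enumerate}[a)]
\item The $a$-th power map permutes the group $\mu_u\subset\bar k^\times$ of $u$-th roots of unity. As it is unramified, every $g\in k(z)^\times$ satisfies
\[\sum_{\zeta\in\mu_u}\operatorname{ord}_\zeta\sigma_a(g)=\sum_{\zeta\in\mu_u}\operatorname{ord}_\zeta g.\]
\item For $w:=z^{1/u}$, the transfer operator
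\[L_u:k(w)\to k(z),\qquad L_u(f)(w):=\frac1u\sum_{\zeta\in\mu_u}f(\zeta w),\]
is $k(z)$-linear and unital. It commutes with $\sigma_a$, since a) gives $\sum_\zeta f(\zeta^aw^a)=\sum_\zeta f(\zeta w^a)$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:irrational}
If $0\neq\beta\in k[z]$ has degree divisible by $a$, then the solution $x$ of \eqref{eq:mahler} is not in $K$.
\end{lemma}
\begin{proof}
Suppose $x\in k(z^{1/(a^ju)})$ with $u\in P$. If $j\geq1$, then the right-hand side of \eqref{eq:mahler} lies in $k(z^{1/(a^{j-1}u)})$. So we can take $j=0$. By Remark~\ref{rem:star}~b), $L_u(x)$ solves \eqref{eq:mahler} as well, whence $x=L_u(x)\in k(z)$.

Let $Z$ be the set of poles of $x$ in $\bar k^\times$. Then $1\notin Z$ because $x\in k[[t]]$. Therefore $x-\beta=(z-1)x(z^a)$ has exactly $a|Z|$ poles in $\bar k^\times$. So $Z$ is empty and $x$ is a non-zero Laurent polynomial in $z$. If its lowest exponent $l$ were negative, then $z^{al}$ would occur in $\beta=x-(z-1)x(z^a)$. Thus $x$ is a polynomial and $\deg\beta=a\deg x+1$, contrary to the assumption.
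\end{proof}

\begin{lemma}\label{lem:inequivalent}
If $r,r'\in\Sigma_0$ and $g\in K^\times$ satisfy $\sigma_a(g)/g=t_r/t_{r'}$, then $r=r'$ and $g\in k$.
\end{lemma}
\begin{proof}
Assume $r\neq r'$. Since $t_{aq}/t_q=\sigma_a(t_q)/t_q$ for all $q\in\Sigma$, we can remove the powers of $a$ from $r$ and $r'$ at the expense of changing $g$. They remain distinct because $\Sigma_0\cap\langle a\rangle=\{1\}$. After applying $\sigma_q$ for a suitable $q\in P$, we arrive at an equation
\[\sigma_a(g)/g=t_u/t_{u'}\quad\text{with }u\neq u'\text{ in }P\text{ and }g\in k(z^{1/a^j})^\times.\]
Solving for $g$ lowers $j$ as in the previous proof, so $g\in k(z)$. By symmetry, we may assume that $u$ does not divide $u'$. The orders of $t_u/t_{u'}$ at the points of $\mu_u$ then add up to $u-\gcd(u,u')>0$. This contradicts Remark~\ref{rem:star}~a).

Hence $r=r'$ and $\sigma_a(g)=g$. As $\sigma_a$ multiplies the degree of a rational function of $z^{1/c^j}$ by $a$, the function $g$ is constant.
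\end{proof}

\begin{definition}
For $i\geq1$, let $x_i\in k[[t]]$ be the solution of \eqref{eq:mahler} for $\beta=z^{ai}$.
\end{definition}

\noindent We combine the two lemmas by looking at a shortest relation, as is customary in Mahler's method, compare \cite{Nis}.

\begin{proposition}\label{prop:independence}
The family $(\sigma_r(x_i))_{r\in\Sigma_0,\,i\geq1}$ is linearly independent in the $K$-vector space $V/K$.
\end{proposition}
\begin{proof}
Suppose $\sum_{j=1}^mf_jy_j\in K$ is a non-trivial relation with $m$ minimal. Here $y_j=\sigma_{r_j}(x_{i_j})$, the pairs $(r_j,i_j)$ are distinct, $f_j\in K^\times$ and $f_1=1$. By \eqref{eq:mahler}, we have $\sigma_a(y_j)\equiv t_{r_j}^{-1}y_j$ modulo $K$. Applying $t_{r_1}\sigma_a$ to the relation and subtracting the original one gives
\[\sum_{j=2}^m\Big(\frac{t_{r_1}}{t_{r_j}}\,\sigma_a(f_j)-f_j\Big)y_j\in K.\]
By minimality, all coefficients vanish. Lemma~\ref{lem:inequivalent} yields $r_j=r_1$ and $f_j\in k$ for all $j$. So the $i_j$ are distinct and $\sum_jf_jx_{i_j}\in K$. But this sum solves \eqref{eq:mahler} for $\beta=\sum_jf_jz^{ai_j}$, which contradicts Lemma~\ref{lem:irrational}.
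\end{proof}

\section{Kazhdan groups}

\noindent We keep the notation of Section~3. It remains to find a group of translations on which $\psi$ has finite cokernel, and a finitely generated ring of operators on it that is normalized by $\psi$.

\begin{definition}
Let $M$ be the subring of $K\cap k[[t]]$ generated by all $z^r$ with $r\in\Z[1/c]$ and all $t_r/t_{r'}$ with $r,r'\in\Sigma$. Let $R$ be the ring of operators on $V$ given by the finite sums $\sum_{r\in\Sigma_0}f_r\sigma_r$ with $f_r\in M$.
\end{definition}

\noindent The ring $M$ is $\Sigma$-invariant, so $R$ is indeed a ring and $M=R\cdot1$ is a cyclic $R$-module.

\begin{lemma}\label{lem:ring}
The following statements hold:
\begin{enumerate}[(i)]
\item $R$ is a finitely generated ring and $\psi R\psi^{-1}=R$.
\item $\psi^j(M)=t^jM$ for all $j\in\N$, and $[M:tM]=p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $M$ is generated by the images of $z^{\pm1}$ and $t/t_c$ under $\sigma_c^i$, $i\in\Z$. The ring they generate contains all $z^r$. Hence it contains $t_r/t_{r'}$ whenever $r/r'$ is an integer. For arbitrary $r,r'\in\Sigma$, choose $j\geq1$ such that $c^jr$ and $c^j/r'$ are integers. Then the claim follows from
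\[\frac{t_r}{t_{r'}}=\frac{t_r}{t_{c^{-j}}}\cdot\frac{t_{c^j}}{t_{r'}}\cdot\prod_{i=-j}^{j-1}\sigma_c^i\Big(\frac t{t_c}\Big).\]
As $c\in\Sigma_0$, the ring $R$ is thus generated by $z^{\pm1}$, $t/t_c$ and the $\sigma_r^{\pm1}$ with $r\in\{c,b_2,\dots,b_d\}$. Moreover,
\begin{equation}\label{eq:conj}
\psi f\psi^{-1}=\sigma_a(f),\qquad\psi\sigma_r\psi^{-1}=(t/t_r)\sigma_r\qquad(f\in M,\ r\in\Sigma).
\end{equation}
Since $t/t_r$ is a unit of $M$, this proves (i).

The first part of (ii) follows inductively from $\psi(t^jM)=tt_a^jM=t^{j+1}M$. Next, $z^{c^i}-1=t_{c^i}\in tM$ for all $i\in\Z$, so every $z^r$ is congruent to $1$ modulo $tM$. Therefore $\sigma_c^i(t_c/t)=\sum_{l=0}^{c-1}z^{lc^i}$ is congruent to $c\in k^\times$, and its inverse to $c^{-1}$. Thus $M=k+tM$. Finally, $1\notin tM$ because $M\subset k[[t]]$.
\end{proof}

\noindent For $n\geq1$, let $\psi$ act diagonally on $V^n$. The affine map
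\[s(v):=\psi(v)+(z^a,z^{2a},\dots,z^{na})\]
is a contraction of $V^n$ with fixed point $x:=(x_1,\dots,x_n)$. The next lemma is a variant of the construction in \cite[Section~2]{NP}.

\begin{lemma}\label{lem:affine}
Let $\Lambda$ be a group of continuous additive automorphisms of $V^n$ that preserves $M^n$ and satisfies $\psi\Lambda\psi^{-1}=\Lambda$. Let $G:=M^n\rtimes\Lambda$ act affinely on $V^n$. Then $\theta(g):=sgs^{-1}$ is an injective endomorphism of $G$ with $[G:\theta(G)]=p^n$, and $G_\theta$ fixes $x$.
\end{lemma}
\begin{proof}
Let $v_j:=s^j(0)\in M^n$ and let $\tau_j\in G$ be the translation by $v_j$. Then $s^j=\tau_j\psi^j$, so Lemma~\ref{lem:ring}~(ii) gives
\[s^jGs^{-j}=\tau_j\big((t^jM)^n\rtimes\Lambda\big)\tau_j^{-1}.\]
For $j=1$, this proves the first claim. It also shows that each $g\in G_\theta$ satisfies $g(v_j)-v_j\in(t^jM)^n$ for all $j$. As $v_j\to x$, we get $g(x)=x$.
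\end{proof}

\noindent For a unital ring $R$, let $E_n(R)$ be the group generated by the elementary $n\times n$ matrices. We rely on three known results:
\begin{enumerate}[(A)]
\item If $R$ is finitely generated and $n\geq3$, then $E_n(R)$ has property~(T), see \cite[Theorem~1.1]{EJ}.
\item If $R$ is finitely generated, then the pair $(R^2\rtimes E_2(R),R^2)$ has relative property~(T), see \cite{Kas}.
\item Finitely generated projective modules over $k[X_1,\dots,X_d]$ are free (Quillen--Suslin), and $\SL_n=E_n$ over this ring for $n\geq3$ (Suslin), see \cite{Lam}.
\end{enumerate}

\begin{theorem}\label{thm:kazhdan}
Every finitely generated linear group $\Gamma$ over a field of characteristic $p$ embeds into an infinite group $G$ with property~(T) that has an injective endomorphism $\theta$ with $[G:\theta(G)]<\infty$ and $G_\theta=\{1\}$. There is such a pair $(G,\theta)$ with $[G:\theta(G)]=p^3$.
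\end{theorem}
\begin{proof}
Let $d\geq1$, $n\geq3$ and $G:=M^n\rtimes E_n(R)$. By Lemma~\ref{lem:ring}~(i), Lemma~\ref{lem:affine} applies and provides $\theta$ with $[G:\theta(G)]=p^n$. If $v\mapsto\lambda v+m$ belongs to $G_\theta$, then $(\lambda-1)x=-m\in K^n$. Write the entries of $\lambda-1$ as $\sum_{r\in\Sigma_0}f_{ijr}\sigma_r$. Then
\[\sum_{j=1}^n\sum_{r\in\Sigma_0}f_{ijr}\,\sigma_r(x_j)\in K\qquad\text{for }1\leq i\leq n.\]
By Proposition~\ref{prop:independence}, all $f_{ijr}$ vanish. So $\lambda=1$ and $m=0$, that is, $G_\theta=\{1\}$.

As $M$ is a cyclic $R$-module, $G$ is a quotient of $H:=R^n\rtimes E_n(R)$. Each coordinate subgroup of $R^n$ lies in the normal subgroup $R^2$ of a copy of $R^2\rtimes E_2(R)$ in $H$. By (B), almost invariant unit vectors for $H$ are uniformly almost invariant under each of these $n$ subgroups, hence under $R^n$. So $(H,R^n)$ has relative property~(T). Together with (A), this shows that $H$ and $G$ have property~(T). In particular, $G$ is finitely generated.

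It remains to choose $d$ and $n$ so that $\Gamma$ embeds. We have $\Gamma\subset\GL_l(\mathcal A)$ for a finitely generated domain $\mathcal A$ over $k$. After inverting one element, $\mathcal A$ is regular. By Noether normalization, $\mathcal A$ is finite over a polynomial subring. Being Cohen--Macaulay, it is projective over this subring, hence free by (C). So $\Gamma$ embeds into $\GL_{n-1}(k[X_1,\dots,X_d])$ for some $d\geq1$ and $n\geq3$. Via $g\mapsto\operatorname{diag}(g,\det g^{-1})$ and (C), it embeds into $E_n(k[X_1,\dots,X_d])$. Finally, distinct field automorphisms are linearly independent, so $R$ contains the group ring $k[\Sigma_0]\cong k[X_1^{\pm1},\dots,X_d^{\pm1}]$.
\end{proof}

\noindent We close by checking that Theorem~\ref{thm:solvable} cannot be extended to all solvable groups.

\begin{example}\label{ex:solvable}
Let $n=1$, let $A\subset M^\times$ be the group generated by all $z^r$ and $t_r/t_{r'}$, and set $\Lambda:=A\rtimes\Sigma$. This group is generated by $z$ together with $t_q/t$ and $\sigma_q$ for the primes $q$ dividing $c$. As $A$ spans $M$, the group $G:=M\rtimes\Lambda$ is finitely generated. It is solvable of derived length at most three. It is not virtually nilpotent, since it contains the lamplighter group $k[z^{\pm1}]\rtimes\langle z\rangle$.

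By \eqref{eq:conj}, Lemma~\ref{lem:affine} applies. Suppose $v\mapsto f\sigma_r\sigma_a^j(v)+m$ fixes $x_1$, where $f\in A$, $r\in\Sigma_0$ and $j\in\Z$. By \eqref{eq:mahler}, $\sigma_a^j(x_1)\equiv hx_1$ modulo $K$ for some $h\in K$ of valuation $-j$. Proposition~\ref{prop:independence} forces $r=1$ and $fh=1$. As $f$ has valuation zero, we get $j=0$, $f=1$ and $m=0$. Hence $G_\theta=\{1\}$. So the condition on normal subgroups in Theorem~\ref{thm:solvable}~(1) cannot be dropped, and the derived length in (2) cannot be raised.
\end{example}

\end{document}
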